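# The ferromagnetic Ising model is in RNC, with or without an external field

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a parallel algorithm that samples from every ferromagnetic Ising model with consistent external fields, including the zero-field model at every temperature on every graph. For $n$ vertices and total variation error $\varepsilon$, it has depth $O(\log n\cdot\log(n/\varepsilon))$ and uses $\mathrm{poly}(n/\varepsilon)$ processors. Earlier RNC samplers valid at all temperatures needed a field bounded away from zero at every vertex. In that regime our algorithm uses a near-linear number of processors instead of a quadratic number. We also obtain RNC approximation of the partition function, and RNC sampling and counting of matchings in arbitrary graphs. The algorithm recombines pairs of matchings along alternating paths and cycles. Its analysis rests on a dimension-free entropy inequality for this operation.

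## 1. Introduction

Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices and $m$ edges. Given $\beta\in[1,\infty)^E$ and $\lambda\in[0,1]^V$, the ferromagnetic Ising distribution on subsets $S\subseteq V$ is
$$
\mu^{\rm Ising}(S)=\frac1{Z^{\rm Ising}}\prod_{e\in E:\ |e\cap S|\ne1}\beta_e\ \prod_{v\in S}\lambda_v .
$$
The zero-field model is $\lambda\equiv1$. With $p_e=1-1/\beta_e$, the associated random-cluster distribution on $\omega\subseteq E$ is
$$
\mu^{\rm RC}(\omega)\propto\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e)\prod_{C\text{ component of }(V,\omega)}\Bigl(1+\prod_{v\in C}\lambda_v\Bigr).
$$
Jerrum and Sinclair [JS93] and Randall and Wilson [RW99] showed that approximate counting and sampling for this model take polynomial time. We show that both can be done in polylogarithmic parallel time.

### Previous results

**With a field.** Chen, Liu, Yin and Zhang [CLYZ25, Theorems 1.1 and 1.2] assume $\beta_e\ge1+\delta$ and $\lambda_v\le1-\delta$ for a constant $\delta>0$. They sample $\mu^{\rm Ising}$ and $\mu^{\rm RC}$ in depth $(\varepsilon^{-1/\log n}\log n)^{O_\delta(1)}$ on $O_\delta(m^2\log(n/\varepsilon))$ processors. The exponent in their depth bound is of order $\delta^{-2}$.

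Harris, Kolmogorov, Liu, Yin and Zhang [HKLYZ26, Section 4.2] also assume a constant slack $\delta$. They give a sampler of depth $O_\delta(\mathrm{polylog}(n/\varepsilon))$ on $\widetilde O_\delta(m^2)$ processors, and an RNC counting algorithm. If the maximum degree $\Delta$ is bounded as well, Swendsen–Wang dynamics mixes in $O_{\beta,\delta,\Delta}(\log n)$ steps [CJMYZ26]. Sequentially, near-linear time is known for constant slack [CZ23].

**Without a field.** RNC samplers are known under high-temperature conditions [LY25; CLYZ25, Theorem 1.3]. For arbitrary graphs and constant $\beta$, Feng, Guo and Zhang [FGZ26] give a sequential sampler running in time $\widetilde O_\beta(n^2)$. To our knowledge, no polylogarithmic-depth sampler was known.

**Matchings.** At fixed activity, Miao and Yin [MY26] sample matchings with near-linear work and depth $\widetilde O(\min\{\Delta,m^{1/3},\sqrt n\})$.

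### New results

Logarithms are natural, $0<\varepsilon\le1/2$, and all constants hidden in $O(\cdot)$ are absolute.

**Theorem 1.** *For any $G$, $\beta\in[1,\infty)^E$ and $\lambda\in[0,1]^V$, put*
$$\delta=\max\{1/n,\ 1-\max_v\lambda_v\},\qquad D=\log(2/\delta).$$
*There is an algorithm that samples $\mu^{\rm Ising}$, and also $\mu^{\rm RC}$, within total variation distance $\varepsilon$. It has depth $O(\log n\cdot\log(n/\varepsilon))$ and uses*
$$(n+m)\Bigl(2+\frac{\log(n/\varepsilon)}{D}\Bigr)^{O(D)}\tag{1}$$
*processors. In particular, the number of processors is:*

1. *$(n/\varepsilon)^{O(1)}$ on every instance, including zero field;*
2. *$(n+m)(\log(n/\varepsilon))^{O(D)}$, which is near-linear for constant $\delta$;*
3. *$(n+m)\,n^{o(1)}$ when $\delta=n^{-o(1)}$ and $\varepsilon=n^{-O(1)}$.*

*Moreover, with probability at least $3/4$, $Z^{\rm Ising}$ can be estimated within a factor $1\pm\varepsilon$ in the same depth on $(n/\varepsilon)^{O(1)}$ processors.*

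Theorem 1 removes both slack assumptions of [CLYZ25, HKLYZ26]. Under those assumptions, it makes the depth independent of $\delta$ and lowers the processor count from $\widetilde O(m^2)$ to $\widetilde O(n+m)$.

**Theorem 2.** *Let an $n$-vertex graph have edge weights $w_e>0$, and put $W=2+\sum_ew_e$. The distribution on matchings $X$ proportional to $\prod_{e\in X}w_e$ can be sampled within total variation distance $\varepsilon$, in depth $O(\log n\cdot\log(nW/\varepsilon))$ on $(nW/\varepsilon)^{O(1)}$ processors. Within the same bounds, its partition function can be estimated within a factor $1\pm\varepsilon$ with probability at least $3/4$.*

Theorem 2 gives RNC approximation of the permanent of dense $0/1$ matrices (Corollary 9). It does not settle the question of Mulmuley, Vazirani and Vazirani [MVV87] for perfect matchings in general bipartite graphs. The exponents in our processor bounds are large, and we do not improve the sequential running time of [FGZ26].

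### Method and credit

We encode the Ising model as a matching model with weights on unmatched vertices. A sequence of $O(\log n)$ small constant-factor changes in these weights connects the target to an easy distribution.

Take two matchings from consecutive distributions, and randomly exchange them on the components of their union. We prove that the first output carries at most $2/3$ of the relative entropy of the pair. If the two distributions were equal, symmetry would give the constant $1/2$. Here they can be almost mutually singular, but the asymmetry within any one component is small, and Lemma 3 shows that this suffices. A recursion tree of logarithmic depth then makes the error small.

Several ingredients have precedents.

- Exchanging alternating components underlies the canonical paths of [JS89].
- Such exchanges are used algorithmically in the genetic dynamics of Rabinovich, Sinclair and Wigderson [RSW92], and between replicas in the recent FPRAS for perfect matchings [OAI26; LM26].
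- Cluster moves between replicas at different parameters go back to Swendsen and Wang [SW86].
- The proof of Lemma 3 is modelled on Carleson-embedding proofs of commutator estimates such as that of [CRW76].
- The reductions in Section 5 are standard [Fis66; JS93; ES88; GJ09; FGW23]. We prove the versions we need.

The new ingredients are the entropy inequality (Lemma 3 and Theorem 4) and the recursive sampler (Theorem 6).

**Conventions.** As in [CLYZ25], we use a CRCW PRAM with unit-cost arithmetic and uniform random reals. Sorting, prefix sums and connected components on inputs of size $s$ take depth $O(\log s)$ on $O(s)$ processors [Col88; SV82]. Our only random choices are biased coins. If $M$ coins are used, rounding each bias to $O(\log(M/\varepsilon))$ bits changes the output law by at most $\varepsilon$, so fair bits also suffice. We write $\mathrm{KL}(Q\|P)=\sum_xQ(x)\log(Q(x)/P(x))$.

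## 2. Relative entropy on a tree under a bounded tilt

Let $P,Q$ be strictly positive distributions on the leaves of a finite rooted tree. For a node $u$, let $P(u)$ and $Q(u)$ be the masses of the leaves below $u$. Whenever $i$ is a non-root node, $u$ denotes its parent, and
$$p_i=P(i)/P(u),\qquad q_i=Q(i)/Q(u).$$
Put $\psi(r)=r-1-\log r\ge0$. For a set $\mathcal S$ of internal nodes, define
$$
K_{\mathcal S}(Q\|P)=\sum_{u\in\mathcal S}Q(u)\sum_{i\text{ child of }u}q_i\log\frac{q_i}{p_i}
=\sum_{i:\ u\in\mathcal S}Q(i)\,\psi(p_i/q_i).
$$
By the chain rule, this equals $\mathrm{KL}(Q\|P)$ when $\mathcal S$ contains every internal node. The bound in the next lemma does not depend on the depth of the tree.

**Lemma 3.** *Let $0<t\le1/100$, and let $g$ map the leaves to $[1-t,1+t]$. Suppose that $\widetilde P=gP$ and $\widetilde Q=gQ$ are both probability distributions. Then for every $\mathcal S$,*
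$$K_{\mathcal S}(\widetilde Q\|\widetilde P)\le K_{\mathcal S}(Q\|P)+80\,t\,\mathrm{KL}(Q\|P).$$

**Proof.** Write $K=\mathrm{KL}(Q\|P)$. For a function $f$ on nodes, let $\Delta f_i=f_i-f_u$. For a function $\phi$ on non-root nodes, let $\|\phi\|^2=\sum_iQ(i)\phi_i^2$. If $f$ vanishes at the root and at every leaf, telescoping along a $Q$-random branch gives
$$\sum_iQ(i)\Delta f_i=0.\tag{2}$$

Define
$$a_u=\mathbb E_P[g\mid u],\qquad b_u=\mathbb E_Q[g\mid u],\qquad c=b-1,\qquad d=b-a.$$
Then $|c|\le t$, $|d|\le2t$ and $|\Delta a|\le2t$. The function $d$ vanishes at the root and at the leaves. Summing over the children of any internal node,
$$\sum_ip_i\Delta a_i=0,\qquad \sum_iq_i\Delta b_i=0.\tag{3}$$
For internal $u$, let $m_u=\sum_{i\text{ child of }u}q_i\Delta d_i$. We bound the three quantities
$$
\xi=\|\Delta d\|,\qquad \zeta=\|d_u\Delta b\|,\qquad R=\sum_{u\text{ internal}}Q(u)\,|d_um_u|
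$$
in terms of one another.

*Step 1.* Apply (2) to $f=d^2$. Since $\Delta(d^2)_i=(\Delta d_i)^2+2d_u\Delta d_i$,
$$\xi^2=-2\sum_uQ(u)d_um_u\le2R.\tag{4}$$

*Step 2.* Apply (2) to $f=c^2d^2$, for which $\Delta f_i=d_u^2\,\Delta(c^2)_i+c_i^2\,\Delta(d^2)_i$. By (3), $\sum_iq_i\Delta(c^2)_i=\sum_iq_i(\Delta b_i)^2$ at every internal node. Hence
$$\zeta^2=-\sum_iQ(i)\,c_i^2\,\Delta(d^2)_i\le-2\sum_iQ(i)\,c_i^2\,d_u\Delta d_i .$$
Substitute $c_i^2=c_u^2+(c_i+c_u)\Delta b_i$ and use Cauchy–Schwarz:
$$\zeta^2\le2t^2R+4t\,\xi\zeta\le2t^2R+8t^2\xi^2+\tfrac12\zeta^2 .$$
Together with (4), this gives
$$\zeta\le6t\sqrt R.\tag{5}$$

*Step 3.* Put $r_i=p_i/q_i$ and $h_i=\sqrt{r_i}-1$, so that $r_i-1=2h_i+h_i^2$. The identity $\psi(r)=(\sqrt r-1)^2+2\psi(\sqrt r)$ shows that $\|h\|^2\le K$. By (3),
$$m_u=-\sum_iq_i\Delta a_i=\sum_i(p_i-q_i)\Delta a_i=\sum_iq_i(2h_i+h_i^2)\Delta a_i .$$
Since $|d_u\Delta a_i|\le4t^2$, it follows that
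$$R\le2\sqrt K\,\|d_u\Delta a\|+4t^2K.$$
Now $\Delta a=\Delta b-\Delta d$, so (4) and (5) give $\|d_u\Delta a\|\le\zeta+2t\xi\le9t\sqrt R$. Thus $R\le18t\sqrt{KR}+4t^2K$. Solving this quadratic inequality gives $\sqrt R\le(9+\sqrt{85})\,t\sqrt K\le19t\sqrt K$. Therefore
$$\xi\le27t\sqrt K,\qquad\zeta\le114t^2\sqrt K.\tag{6}$$

*Step 4.* We have $\widetilde P(i)=a_iP(i)$ and $\widetilde Q(i)=b_iQ(i)$. The tilted transition probabilities therefore satisfy $\widetilde p_i/\widetilde q_i=r_i\rho_i$, where
$$\rho_i=\frac{a_ib_u}{a_ub_i},\qquad \rho_i-1=\frac{d_u\Delta b_i-b_u\Delta d_i}{a_ub_i}.$$
By (6) and $t\le1/100$,
$$|\rho_i-1|\le\Bigl(\frac{1+t}{1-t}\Bigr)^2-1\le5t,\qquad
\|\rho-1\|\le\frac{\zeta+(1+t)\xi}{(1-t)^2}\le30t\sqrt K .$$
We use the identity $\psi(r\rho)=\psi(r)+\psi(\rho)+(r-1)(\rho-1)$, and the bound $\psi(\rho)\le(\rho-1)^2$ for $\rho\ge1/2$. They give
$$
\begin{aligned}
\sum_{i:\ u\in\mathcal S}Q(i)\psi(r_i\rho_i)
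&\le K_{\mathcal S}(Q\|P)+\|\rho-1\|^2+2\|h\|\,\|\rho-1\|+5t\|h\|^2\\
&\le K_{\mathcal S}(Q\|P)+(900t^2+60t+5t)K\\
&\le K_{\mathcal S}(Q\|P)+74tK .
\end{aligned}
$$
Finally, $\widetilde Q(i)\le(1+t)Q(i)$, $\psi\ge0$ and $K_{\mathcal S}(Q\|P)\le K$. Hence
$$K_{\mathcal S}(\widetilde Q\|\widetilde P)\le(1+t)\bigl(K_{\mathcal S}(Q\|P)+74tK\bigr)\le K_{\mathcal S}(Q\|P)+80tK.\qquad\blacksquare$$

## 3. Crossover and the entropy inequality

From now on, $t=1/256$ and $\tau=1+1/1024$. Note that $\tau^2\le1+t$.

Let $H=(U,F)$ be a graph with edge weights $w_e>0$. Given *monomer weights* $y\in[0,\infty)^U$, a matching $X$ has weight
$$\mathrm{wt}_y(X)=\prod_{e\in X}w_e\prod_{v\text{ unmatched in }X}y_v .$$
We assume that some matching has positive weight, and let $\mu_y\propto\mathrm{wt}_y$.

Call $y$ and $z$ *close* if $\tau^{-1}y_v\le z_v\le\tau y_v$ for every $v$. In this section $y$ and $z$ are close. Then $\mu_y$ and $\mu_z$ have the same support $\Omega$. Put $P=\mu_y\otimes\mu_z$.

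A *block* of $(X,Y)\in\Omega^2$ is the vertex set $C$ of a connected component of $(U,X\cup Y)$. Let $X_C,Y_C$ be the restrictions of $X,Y$ to $C$. *Swapping* $C$ exchanges $X_C$ and $Y_C$. This keeps the pair in $\Omega^2$ and preserves all blocks. It multiplies $P(X,Y)$ by
$$
g(C,X_C,Y_C)=\prod_{\substack{v\in C\text{ unmatched}\\ \text{in }X\text{ only}}}\frac{z_v}{y_v}\ \prod_{\substack{v\in C\text{ unmatched}\\ \text{in }Y\text{ only}}}\frac{y_v}{z_v}.
$$
Every component is a path (possibly a single vertex) or a cycle, and only the endpoints of a path can be unmatched. So there are at most two factors, and
$$1-t\le g\le1+t.\tag{7}$$

The **crossover** $\mathrm{Cross}_{y,z}(X,Y)$ swaps each block independently with probability $g/(1+g)$.

The *orbit* of a pair is the set of pairs reachable from it by swaps. Conditioned on an orbit, $P$ is a product distribution over blocks, and the crossover samples exactly from this conditional distribution. Call a distribution $Q$ on $\Omega^2$ *balanced* if $Q/P$ is constant on each orbit. Thus the crossover preserves $P$, and its output law is balanced for every input law.

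**Theorem 4.** *If $Q$ is balanced and $\nu$ is its first marginal, then*
$$\mathrm{KL}(\nu\|\mu_y)\le\tfrac23\,\mathrm{KL}(Q\|\mu_y\otimes\mu_z).$$

**Proof.** Mixtures of $Q$ and $P$ are balanced. By continuity, we may therefore assume that $Q$ is positive on $\Omega^2$. We use induction on $|U|$; the empty graph is trivial.

Fix $v\in U$. Define the *record* $T(X,Y)=(C,X_C,Y_C)$, where $C$ is the block containing $v$. Let $P^+,Q^+$ be the laws of $T(X,Y)$ under $P,Q$. Let $P^-,Q^-$ be the laws of $T(Y,X)$.

For a record $T=(C,A,B)$, let $\mathcal A_T\subseteq\Omega$ be the set of matchings whose edges meeting $C$ are exactly $A$. Put
$$K=\mathrm{KL}(Q^+\|P^+),\qquad I=\sum_TQ^+(T)\log\frac{\nu(\mathcal A_T)}{\mu_y(\mathcal A_T)}.$$
Steps 1 and 2 prove that $I\le\frac23K$.

*Step 1: the two orders differ by a bounded tilt.* Swapping the block of $v$ is a bijection from $\{T(X,Y)=T\}$ to $\{T(Y,X)=T\}$. It multiplies $P$ by $g(T)$. Since $Q$ is balanced, it multiplies $Q$ by the same factor. Hence
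$$P^-=gP^+,\qquad Q^-=gQ^+.\tag{8}$$

*Step 2: a decision tree for the record.* The following deterministic procedure finds the record of an ordered pair of matchings. A query names a vertex and one of the two matchings. The answer is that vertex's partner in that matching, or "unmatched". Initially only $v$ is discovered. While some query about a discovered vertex is unasked, ask the first such query in a fixed order, and mark any returned partner as discovered.

Consider the decision tree of this procedure on $\Omega^2$. Its leaves correspond bijectively to records. Let $\mathcal S_1$ and $\mathcal S_2$ be the sets of nodes that query the first and the second matching, respectively. The inputs reaching a node $u$ form a rectangle $\mathcal A_u\times\mathcal B_u$. At $u\in\mathcal S_1$, the children partition $\mathcal A_u$ and leave $\mathcal B_u$ unchanged. The symmetric statement holds at $u\in\mathcal S_2$. At a leaf $T$, the first side of the rectangle is the set $\mathcal A_T$ defined above.

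Run the procedure on $(X,Y)$. Because $P$ is a product, the transition probabilities of $P^+$ at $u\in\mathcal S_1$ are $p_i=\mu_y(\mathcal A_i)/\mu_y(\mathcal A_u)$. The numbers $\nu_i=\nu(\mathcal A_i)/\nu(\mathcal A_u)$ also form a probability vector on the children of $u$. Let $q_i$ be the transition probabilities of $Q^+$. Telescoping along each branch, and using $\sum_iq_i\log(q_i/\nu_i)\ge0$, we get
$$I=\sum_{u\in\mathcal S_1}Q^+(u)\sum_iq_i\log\frac{\nu_i}{p_i}\le K_{\mathcal S_1}(Q^+\|P^+).\tag{9}$$

Now run the same procedure on $(Y,X)$. The queries about $X$ are now those in $\mathcal S_2$. The second side of the final rectangle is again $\mathcal A_{T(X,Y)}$. The same argument therefore bounds the same quantity $I$:
$$I\le K_{\mathcal S_2}(Q^-\|P^-).\tag{10}$$

By (7) and (8), Lemma 3 applies. Adding (9) and (10) gives
$$2I\le K_{\mathcal S_1}(Q^+\|P^+)+K_{\mathcal S_2}(Q^+\|P^+)+80tK=(1+80t)K\le\tfrac43K .$$

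*Step 3: the other blocks.* Fix a record $T=(C,A,B)$. The pairs with this record are exactly the pairs $(A\cup X',B\cup Y')$, where $X',Y'$ are positive-weight matchings of $H-C$. Let $P^T,Q^T$ be the conditional laws of $(X',Y')$. Then $P^T=\mu_y^{H-C}\otimes\mu_z^{H-C}$, and $Q^T$ is balanced for $H-C$. Let $\nu^T$ be the first marginal of $Q^T$.

For $X\in\mathcal A_T$,
$$\log\frac{\nu(X)}{\mu_y(X)}=\log\frac{\nu(\mathcal A_T)}{\mu_y(\mathcal A_T)}+\log\frac{\nu(X\mid\mathcal A_T)}{\mu_y(X\mid\mathcal A_T)}.$$
Identify $X\in\mathcal A_T$ with $X'$, so that $\mu_y(\cdot\mid\mathcal A_T)=\mu_y^{H-C}$. Under $Q$, conditioned on the record $T$, the last term has expectation
$$\mathrm{KL}(\nu^T\|\mu_y^{H-C})-\mathrm{KL}\bigl(\nu^T\,\|\,\nu(\cdot\mid\mathcal A_T)\bigr).$$
By induction this is at most $\frac23\mathrm{KL}(Q^T\|P^T)$. Averaging over $T$ and using the chain rule,
$$\mathrm{KL}(\nu\|\mu_y)\le\tfrac23K+\tfrac23\sum_TQ^+(T)\,\mathrm{KL}(Q^T\|P^T)=\tfrac23\,\mathrm{KL}(Q\|P).\qquad\blacksquare$$

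**Corollary 5.** *Let $X\sim\nu_1$ and $Y\sim\nu_2$ be independent random elements of $\Omega$. The law $\nu$ of the first output of $\mathrm{Cross}_{y,z}(X,Y)$ satisfies*
$$\mathrm{KL}(\nu\|\mu_y)\le\tfrac23\bigl(\mathrm{KL}(\nu_1\|\mu_y)+\mathrm{KL}(\nu_2\|\mu_z)\bigr).$$

**Proof.** The law $Q$ of the output pair is balanced. Since the crossover preserves $P$, data processing gives
$$\mathrm{KL}(Q\|P)\le\mathrm{KL}(\nu_1\otimes\nu_2\|P)=\mathrm{KL}(\nu_1\|\mu_y)+\mathrm{KL}(\nu_2\|\mu_z).$$
Now apply Theorem 4. $\blacksquare$

## 4. The sampler

A *ladder* is a sequence $y^0,\dots,y^L$ of monomer weights, with $L\ge1$, in which consecutive vectors are close. Write $\mu_i=\mu_{y^i}$ and $N=|U|\ge2$.

> **Sample$(i,k)$**
>
> 1. If $i=0$ or $k=0$, return a fresh sample from $\mu_0$.
> 2. Independently and in parallel, compute $X=\mathrm{Sample}(i,k-1)$ and $Y=\mathrm{Sample}(i-1,k-1)$.
> 3. Return the first output of $\mathrm{Cross}_{y^i,y^{i-1}}(X,Y)$.

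**Theorem 6.** *Let $k=\lceil6(L\log4+\log(N/\varepsilon^2))\rceil$. The output of $\mathrm{Sample}(L,k)$ is within total variation distance $\varepsilon$ of $\mu_L$. The algorithm uses*
$$\Lambda=\sum_{j\le L}\binom kj\le\min\{2^k,(ek/L)^L\}$$
*independent samples from $\mu_0$. Given these, it runs in depth $O(k\log N)$ on $O(\Lambda N)$ processors.*

**Proof.** Let $\mathcal E(i,j)$ be the relative entropy of the law of $\mathrm{Sample}(i,j)$ with respect to $\mu_i$. We claim that
$$\mathcal E(i,j)\le N\,4^i\,(5/6)^j.\tag{11}$$

Clearly $\mathcal E(0,j)=0$. From $y^0$ to $y^i$, the weight of each matching changes by a factor at most $\tau^{iN}$ in either direction, and so does the total weight. Hence $\mathcal E(i,0)\le2iN\log\tau\le N4^i$. For $i,j\ge1$, Corollary 5 and induction on $j$ give
$$\mathcal E(i,j)\le\tfrac23\bigl(\mathcal E(i,j-1)+\mathcal E(i-1,j-1)\bigr)\le\tfrac23\cdot\tfrac54\cdot N4^i(5/6)^{j-1}.$$
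This proves (11). Since $5/6\le e^{-1/6}$, we get $\mathcal E(L,k)\le\varepsilon^2$. Pinsker's inequality gives the accuracy claim.

The number of leaves in the recursion tree of $\mathrm{Sample}(i,j)$ satisfies Pascal's recurrence, and equals $1$ when $i=0$ or $j=0$. It is therefore $\sum_{l\le i}\binom jl$. The stated bounds on $\Lambda$ are standard, since $1\le L\le k$.

The recursion tree has depth at most $k$, and its shape is fixed in advance. Processors can be assigned to its nodes in depth $O(k)$ using the leaf counts. We evaluate the tree level by level from the leaves, storing matchings as partner arrays.

One crossover computes the components of a graph with $N$ vertices and at most $N$ edges. In each component it evaluates $g$ from at most two endpoints, tosses one coin, and copies partners. This takes depth $O(\log N)$ on $O(N)$ processors. Each level has at most $\Lambda$ nodes. $\blacksquare$

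## 5. The Ising model: proof of Theorem 1

### 5.1 The subgraph representation

Put
$$x_e=\frac{\beta_e-1}{\beta_e+1}\in[0,1),\qquad y_v=\frac{1-\lambda_v}{1+\lambda_v}\in[0,1].$$
For $\eta\subseteq E$, let $\partial\eta$ be its set of odd-degree vertices. Define
$$\pi_{x,y}(\eta)=\frac1{Z(x,y)}\prod_{e\in\eta}x_e\prod_{v\in\partial\eta}y_v ,$$
where $Z(x,y)$ is the normalizing sum. Then
$$
Z(x,y)=2^{-n}\sum_{\sigma\in\{\pm1\}^V}\ \prod_{uv\in E}(1+x_{uv}\sigma_u\sigma_v)\prod_{v}(1+y_v\sigma_v)
=2^{-n}\prod_e(1-x_e)\prod_v(1+y_v)\cdot Z^{\rm Ising}.\tag{12}
$$
The first equality follows by expanding the products. The second uses $(1+x_e)/(1-x_e)=\beta_e$ and $(1-y_v)/(1+y_v)=\lambda_v$.

Let $\theta$ be any one of the parameters $x_e,y_v$, and fix the others in $[0,1]$. Then
$$Z=Z_0+\theta Z_1\qquad\text{with }0\le Z_1\le Z_0.\tag{13}$$
Here $Z_1\ge0$ follows from the subgraph sum. In the spin sum of (12), $Z_0$ is a sum of nonnegative terms and $Z_1$ is a signed sum of the same terms. This gives $Z_1\le Z_0$.

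**Lemma 7** (cf. [ES88; GJ09; FGW23]). *A sample from $\pi_{x,y}$ can be converted into samples from $\mu^{\rm Ising}$ and $\mu^{\rm RC}$ in depth $O(\log n)$ on $O(n+m)$ processors.*

**Proof.** Add a vertex $*$, and join it to each $v\in V$ by an edge with parameter $x_{v*}=y_v$. Extend $\eta$ by the edges $v*$ with $v\in\partial\eta$. The result $\hat\eta$ is an even subgraph of the enlarged graph. Every even subgraph arises exactly once in this way, with probability proportional to $\prod_{e\in\hat\eta}x_e$.

Obtain $\omega\supseteq\hat\eta$ by adding each remaining edge $e$ independently with probability $x_e$. If $\omega$ has $\kappa(\omega)$ components, it contains $2^{|\omega|-(n+1)+\kappa(\omega)}$ even subgraphs. Therefore
$$\Pr[\omega]\propto2^{\kappa(\omega)}\prod_{e\in\omega}2x_e\prod_{e\notin\omega}(1-x_e).\tag{14}$$

Give each component an independent uniform sign. The resulting $\sigma$ has probability proportional to
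$$\prod_{e=uv}\bigl(1-x_e+2x_e\mathbf 1[\sigma_u=\sigma_v]\bigr)=\prod_{e=uv}(1+x_e\sigma_u\sigma_v),$$
where the products run over the enlarged graph. Hence $S=\{v:\sigma_v\ne\sigma_*\}$ has law $\mu^{\rm Ising}$.

For the random-cluster model, divide each edge factor in (14) by $1+x_e$. The open and closed weights become $p_e$ and $1-p_e$ on $E$. They become $1-\lambda_v$ and $\lambda_v$ on the edge $v*$. Now sum over the edges at $*$. A component $C$ of $(V,\omega\cap E)$ contributes $2\prod_{v\in C}\lambda_v$ if it is not attached to $*$, and $1-\prod_{v\in C}\lambda_v$ if it is. These add up to $1+\prod_{v\in C}\lambda_v$, so $\omega\cap E$ has law $\mu^{\rm RC}$. $\blacksquare$

This conversion cannot increase total variation error. It therefore suffices to sample $\pi_{x,y}$.

### 5.2 Subgraphs as matchings

Delete the edges with $x_e=0$, which never occur in $\eta$. If no edge remains, then $\eta=\emptyset$ and we are done. Otherwise we build a graph $H$ by a variant of Fisher's construction [Fis66].

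For each vertex $v$ with incident edges $e_1,\dots,e_d$, where $d\ge1$, create $d$ *cells*
$$\{P_1,R_1\},\ \{L_2,P_2,R_2\},\ \dots,\ \{L_d,P_d,R_d\}$$
and one further node $O_v=L_{d+1}$. The node $P_j$ is the *port* of $e_j$ at $v$. The edges of $H$ are:

- all edges inside each cell, with weight $1$;
- *links* $R_jL_{j+1}$ for $1\le j\le d$, with weight $1$;
- for each edge $e$ of $G$, a *link* between its two ports, with weight $1/x_e$.

The graph $H$ has at most $6m$ nodes, and each node lies on exactly one link. Given $z\in(0,1]^V$, give $O_v$ monomer weight $z_v$, and give all other nodes monomer weight $0$. For a matching $X$, let $\eta(X)$ be the set of edges of $G$ whose link is *not* in $X$.

**Lemma 8.** *The map $X\mapsto\eta(X)$ is a bijection from positive-weight matchings to edge subsets. It carries the matching distribution to $\pi_{x,z}$. The map and its inverse can be computed in depth $O(\log n)$ on $O(n+m)$ processors.*

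**Proof.** Call a node *free* if its link is not in $X$. A positive-weight matching must match the free nodes of each cell to one another. A cell is a clique on at most three nodes. So this is possible exactly when the cell has an even number of free nodes, and it is then possible in exactly one way.

By induction on $j$, these parity conditions say that $R_j$ is free exactly when $|\eta(X)\cap\{e_1,\dots,e_j\}|$ is odd. Thus every $\eta$ comes from exactly one $X$, which can be computed by prefix sums.

In particular, $O_v$ is unmatched exactly when $v\in\partial\eta$. The weight of $X$ is therefore
$$\prod_{e\notin\eta}x_e^{-1}\prod_{v\in\partial\eta}z_v\ \propto\ \prod_{e\in\eta}x_e\prod_{v\in\partial\eta}z_v.\qquad\blacksquare$$

### 5.3 Sampling

Put $y^*_v=\max\{y_v,1/n\}$. Since $y_v\ge(1-\lambda_v)/2$, we have $\delta/2\le y_v^*\le1$. Define
$$L=\lceil D/\log\tau\rceil=\Theta(D),\qquad z^i_v=\max\{y^*_v,\tau^{-i}\}\quad(0\le i\le L).$$
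These vectors define a ladder on $H$, with $z^0\equiv1$ and $z^L=y^*$.

Under $\pi_{x,z^0}$ the edges are independent, and $e$ is present with probability $x_e/(1+x_e)$. By Lemma 8, we can therefore sample $\mu_0$ exactly in depth $O(\log n)$ on $O(n+m)$ processors. Theorem 6 now samples $\pi_{x,y^*}$ to any desired accuracy.

To pass from $y^*$ to $y$, accept $\eta\sim\pi_{x,y^*}$ with probability $\prod_{v\in\partial\eta}y_v/y_v^*$, using one coin for each factor. An accepted sample has law $\pi_{x,y}$. By (13), raising one parameter by at most $1/n$ multiplies $Z$ by at most $1+1/n$. The acceptance probability is therefore
$$\frac{Z(x,y)}{Z(x,y^*)}\ge(1+1/n)^{-n}\ge1/e .$$

Run $J=\lceil e\log(2/\varepsilon)\rceil$ independent trials in parallel, each using Theorem 6 with accuracy $\varepsilon/(2J)$. Return the first accepted sample, or $\emptyset$ if there is none. The total variation error is at most $\varepsilon/2+(1-1/e)^J\le\varepsilon$. Finally, apply Lemma 7.

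**Resources.** Let $\ell=\log(n/\varepsilon)$, so that $\log2\le D\le\log(2n)\le\ell$. In Theorem 6 we have $k=O(D+\ell)=O(\ell)$. The depth is therefore $O(\ell\log n)$.

The number of processors is $O\bigl((n+m)J(ek/L)^L\bigr)$. Here $(ek/L)^L\le(2+\ell/D)^{O(D)}$. Also $J=O(\ell)$, and $\ell\le(1+\ell/D)^{2D}$ by Bernoulli's inequality. This proves (1).

Item 1 of Theorem 1 follows from $(2+\ell/D)^D\le2^De^{\ell/2}\le e^{2\ell}$. Item 2 follows from $D\ge\log2$. For item 3, $D=o(\log n)$ and $\ell=O(\log n)$ imply $D\log(2+\ell/D)=o(\log n)$.

### 5.4 Counting

By (12), it suffices to estimate $Z(x,y)$. Order the edges as $e_1,\dots,e_m$. Let $Z^{(j)}$ and $\pi^{(j)}$ be the subgraph partition function and distribution of $(V,\{e_1,\dots,e_j\})$. Then $Z^{(0)}=1$, and by (13),
$$Z^{(j-1)}/Z^{(j)}=\pi^{(j)}(e_j\notin\eta)\ge1/2 .$$

We estimate these $m$ probabilities in parallel. For each, use $O(m^2\varepsilon^{-2}\log(2m))$ independent samples of accuracy $\varepsilon/(16m)$. By Hoeffding's inequality, with probability at least $3/4$ every estimate has additive error at most $\varepsilon/(8m)$, and hence relative error at most $\varepsilon/(4m)$. The reciprocal of their product is then within a factor $1\pm\varepsilon$ of $Z(x,y)$. Averaging and multiplying add depth $O(\log(n/\varepsilon))$. This completes the proof of Theorem 1. $\blacksquare$

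## 6. Matchings

**Proof of Theorem 2.** Apply Theorem 6 to the input graph, with accuracy $\varepsilon/2$ and the ladder
$$L=\lceil\log W/\log\tau\rceil,\qquad y^i\equiv\tau^{L-i}.$$
Then $\mu_L$ is the target distribution, $k=O(\log(nW/\varepsilon))$, and $\Lambda\le2^k=(nW/\varepsilon)^{O(1)}$.

It remains to sample $\mu_0$. Put $w'_e=w_e\tau^{-2L}$, so that $\sum_ew'_e\le1/W\le1/2$. Include each edge independently with probability $w'_e/(1+w'_e)$. Conditioned on being a matching, the result has law $\mu_0$. It is empty, and hence a matching, with probability at least $1/2$.

At each leaf of the recursion, run $\lceil\log_2(2\Lambda/\varepsilon)\rceil$ such trials in parallel. Use the first success, or the empty matching if all trials fail. This adds at most $\varepsilon/2$ to the total variation error, and stays within the stated resources.

For counting, add the edges one at a time as in Section 5.4. The $j$-th ratio is the probability that $e_j$ is absent from the random matching. Deleting $e_j$ from a matching leaves a matching, so this probability is at least $1/(1+w_{e_j})\ge1/W$. Hence $(nW/\varepsilon)^{O(1)}$ parallel samples of accuracy $\varepsilon/(8mW)$ suffice. $\blacksquare$

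**Corollary 9.** *Let $M_j$ be the number of $j$-edge matchings in a graph with an even number $n$ of vertices. Suppose that $M_{n/2}>0$ and $M_{n/2-1}\le rM_{n/2}$ for a given $r\ge1$. Then a uniform perfect matching can be sampled within total variation distance $\varepsilon$, and $M_{n/2}$ can be estimated within a factor $1\pm\varepsilon$ with probability at least $2/3$. Both algorithms have depth $O(\log n\cdot\log(nr/\varepsilon))$ and use $(nr/\varepsilon)^{O(1)}$ processors.*

**Proof.** The sequence $(M_j)$ is log-concave [HL72], so $M_{n/2-j}\le r^jM_{n/2}$. Set every edge weight to $2r$. A random matching is then perfect with probability $q\ge1/\sum_{j\ge0}2^{-j}=1/2$. Conditioned on being perfect, it is uniform. Parallel rejection sampling with Theorem 2 gives the sampler.

For counting, $M_{n/2}=qZ/(2r)^{n/2}$, where $Z$ is the matching partition function. Estimate $Z$ by Theorem 2 and $q$ by sampling. $\blacksquare$

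One may take $r=O(n^2)$ for graphs of minimum degree at least $n/2$, and for balanced bipartite graphs of minimum degree at least $n/4$ [JS89]. In particular, the permanent of a $0/1$ matrix in which every row and column is at least half ones can be approximated in RNC.
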